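\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\RR{\mathbb R}
\def\bA{\mathbb A}
\def\A{\mathcal A}
\def\T{\mathcal T}
\def\G{\mathcal G}
\def\R{\mathcal R}
\def\D{\mathcal D}
\def\SG{\mathcal S}
\def\TT{\mathrm T}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title{Symplectic groupoid and higher Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the geometry behind the general symplectic leaves of Bondal's groupoid of unipotent upper-triangular $n\times n$ matrices. The matrices given by positive Chekhov--Shapiro cluster variables form a connected component of the locus where all roots of $\det(\bA-\mu\bA^\TT)$ are real of sign $(-1)^{n-1}$. The reflection group attached to each of them is discrete and is a free product. Gluing two such groups, we obtain a connected component of the $O(m,n-m)$-character variety, $m=[n/2]$, of the sphere with $2n$ cone points of order two. It is homeomorphic to $\RR^{n(n-1)}$ and consists of discrete, faithful, Anosov representations, which are generically Zariski dense. For $n\ge6$ none of them is $\Theta$-positive, so these components are higher Teichm\"uller spaces of a new kind.
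\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

\subsection{Symplectic groupoid and geodesic functions}

Denote by $\A_n$ the space of real upper-triangular $n\times n$ matrices $\bA=(a_{ij})$ with unit diagonal, and put $m=[n/2]$. Bondal's symplectic groupoid \cite{Bondal} is
\[
\mathcal M=\bigl\{(B,\bA)\in GL_n(\RR)\times\A_n \bigm| B\bA B^\TT\in\A_n\bigr\}.
\]
It induces on $\A_n$ the Poisson bracket of Nelson--Regge, Dubrovin and Ugaglia \cite{NR,Dub,Ug}. The braid group acts by Poisson maps, and the Casimirs are the coefficients of the characteristic equation
\begin{equation}\label{eq:char}
\det(\bA-\mu\bA^\TT)=0 .
\end{equation}

For small $n$ this structure describes hyperbolic surfaces. Chekhov and Fock \cite{ChF} realized the $a_{ij}$ as geodesic functions on a surface with one or two holes. Chekhov and Shapiro \cite{ChSh2} used the groupoid itself to describe closed surfaces of genus $n-1$ for small $n$. As $n$ grows, hyperbolic surfaces account only for degenerate leaves \cite{ChM}, on which $\operatorname{rank}(\bA+\bA^\TT)\le4$. The reduction to these leaves is studied in \cite{geom,Choi}.

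The general leaves nevertheless behave like Teichm\"uller spaces. They have cluster coordinates in which all $a_{ij}$ are sums of positive monomials \cite{ChSh1}. Chekhov, Shapiro and Huang \cite{CSH} proved that the roots of \eqref{eq:char} are $(-1)^{n-1}$ times monomials in these coordinates, as happens for the monodromy around a hole. In the absence of an underlying geometry, the $a_{ij}$ are called \emph{formal} geodesic functions \cite{Choi}.

\subsection{Results}

We construct this geometry for all $n$. Following \cite{Dub,FW}, regard $\bA+\bA^\TT$ as the Gram matrix of $n$ points on a quadric, and consider the group generated by the half-turns about these points. For us the quadric is a pseudo-hyperbolic space with isometry group $O(m,n-m)$.

Theorem~\ref{th:A} concerns the matrices $\bA$. Those with positive cluster coordinates form a connected component of the set where all roots of \eqref{eq:char} are real of sign $(-1)^{n-1}$. For each of them the half-turns generate a discrete free product. The $a_{ij}$ are then true geodesic functions: $a_{ij}=2\cosh(\ell/2)$, where $\ell$ is the translation length of a product of two half-turns. For fixed Casimirs, the braid group modulo its center acts properly discontinuously.

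Our main result, Theorem~\ref{th:M}, concerns the groupoid. A pair $(B,\bA)$ glues two such groups into a representation of the fundamental group $\Pi_n$ of the sphere with $2n$ cone points of order two. We prove the following.
\begin{quote}\itshape
For every $n\ge3$, the space of conjugacy classes of representations $\Pi_n\to O(m,n-m)$ has a connected component which is homeomorphic to $\RR^{n(n-1)}$ and consists of discrete, faithful, projective Anosov representations. For $n\ge6$ they are not $\Theta$-positive on any surface subgroup of finite index.
\end{quote}

A component consisting of discrete and faithful representations is called a \emph{higher Teichm\"uller space} \cite{Wi}. The basic examples are the Hitchin components \cite{Hit,Lab,FG} and the maximal components \cite{BIW}. Guichard and Wienhard \cite{GW} proposed $\Theta$-positivity as the common source of such components for closed surfaces; see \cite{GLW,BP}. Hitchin components of orbifolds were described in \cite{ALS}. Other families of Anosov representations of surface groups come from cyclic Higgs bundles \cite{Zh,BDL}, and there are components of discrete representations for manifolds of higher dimension \cite{BK}. For a cocompact Fuchsian group and a simple Lie group of higher rank, we know of no earlier positive-dimensional higher Teichm\"uller space which is generically Zariski dense and not $\Theta$-positive. Our theorem shows that the Guichard--Wienhard picture does not extend to orbifolds. It says nothing against this picture for closed surfaces.

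The proofs are by induction from $n-2$ to $n$. A null eigenvector of the product of all half-turns produces an ideal $n$-gon. Each of its $n-2$ triangles contributes one half-turn to the holonomy of the normal space, whose dimension is $n-2$. So a matrix of size $n$ amounts to a matrix of size $n-2$ and $2n-3$ shear coordinates. This step is a partial abelianization in the spirit of \cite{GMN,AGRW}. As in \cite{GW}, we use a convex cone in a unipotent radical. Our cone, however, is invariant only under the discrete group from the previous step, and not under a Levi subgroup. The outcome is that each representation dominates a Fuchsian one, a property known for maximal representations in rank two \cite{CTT}.

\section{Configurations of half-turns}\label{s:conf}

\subsection{Notations}

Let $V_1$ be a positive definite line and $V_2$ a plane of signature $(1,1)$. For $n\ge3$ put $N=V_{n-2}$, write $(\,,)$ for the form on $N$, and set
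\[
V_n=\RR e\oplus N\oplus\RR f,\qquad x=(x^+,\nu,x^-),\qquad \<x,x\>=2x^+x^--(\nu,\nu).
\]
Thus $O(V_n)\cong O(m,n-m)$. A \emph{point} is a vector $v$ with $\<v,v\>=2$. The \emph{half-turn} about it is $\rho_v(x)=\<x,v\>v-x$.

A \emph{configuration} is an $n$-tuple $v=(v_1,\dots,v_n)$ of points of $V_n$. Its \emph{matrix} $\bA\in\A_n$ has entries $a_{ij}=\<v_i,v_j\>$ for $i<j$. The group $\Gamma_n=\<\gamma_1,\dots,\gamma_n\mid\gamma_j^2=1\>$ acts on $V_n$ by $\gamma_j\mapsto\rho_j:=\rho_{v_j}$. We write $c$ both for the \emph{Coxeter element} $\gamma_n\cdots\gamma_1$ and for its image.

Let $P:\RR^n\to V_n$ send the standard basis to $v$, so that $P^*P=\bA+\bA^\TT$. Expanding the product gives the classical identities
\begin{equation}\label{eq:cox}
c=(-1)^n\bigl(1-P\bA^{-\TT}P^*\bigr),\qquad \det(x-c)=\det\bigl(x\bA^\TT+(-1)^n\bA\bigr).
\end{equation}
Hence the eigenvalues of $c$ are $(-1)^{n-1}$ times the roots of \eqref{eq:char}. Let $\A_n^+\subset\A_n$ be the set where these numbers are all real and positive. On $\A_n^+$ they are $\lambda_i^{\pm1}$ with $\lambda_1\ge\dots\ge\lambda_m\ge1$, together with $1$ if $n$ is odd. For $n=1$ we put $\lambda_1=1$.

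For $b\in N$, $\tau>0$ and $g\in O(N)$ we use the isometries
\begin{gather*}
U(b)x=\bigl(x^++(\nu,b)+\tfrac12(b,b)x^-,\ \nu+x^-b,\ x^-\bigr),\qquad D(\tau,g)x=(\tau x^+,g\nu,\tau^{-1}x^-),\\
Jx=(x^-,\nu,x^+),\qquad Ex=(x^+,-\nu,x^-),\qquad L(b)=JU(b)J,
\end{gather*}
and we write $D(\tau)=D(\tau,1)$. The map $E$ commutes with $J$ and $D(\tau,g)$, and
\begin{gather*}
U(b)U(b')=U(b+b'),\qquad EU(b)=U(-b)E,\\
D(\tau,g)U(b)=U(\tau gb)D(\tau,g),\qquad JD(\tau,g)=D(\tau^{-1},g)J .
\end{gather*}
The half-turn about the point $o=e+f$ is $JE$. For a point $d\in N$ and $s>0$ we have
\begin{equation}\label{eq:tri}
U(-sd)\,L(d/s)=E\,L(d/s)\,J\,D(s^{-2},\rho_d).
\end{equation}
Indeed, both sides send $e$ to $s^{-2}f$, $f$ to $(s^2,-sd,1)$, and $\nu\in N$ to $(0,-\rho_d\nu,(\nu,d)/s)$.

\subsection{Extension and reduction}

Let $n\ge3$. Take a configuration $(d_1,\dots,d_{n-2})$ in $N$, with matrix $\bA'$ and Coxeter element $c'$, and positive numbers $s_1,\dots,s_{n-2}$, $t_1,\dots,t_n$. Put
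\[
z_1=0,\qquad z_{j+1}=z_j+s_jd_j,\qquad \xi_j=U(z_j)f\quad(1\le j\le n-1),\qquad \xi_0=\xi_n=e .
\]
The $\xi_j$ are null vectors, and for $1\le i,j\le n-1$ we have $\<e,\xi_j\>=1$ and $\<\xi_i,\xi_j\>=\frac12(z_i-z_j,z_i-z_j)$. We regard them as the vertices of an ideal polygon and mark one point on each side.

\begin{definition}
The \emph{extension} of $(d_j)$ with parameters $s,t$ is the configuration
\begin{equation}\label{eq:ext}
v_j=\frac{\xi_{j-1}}{t_j\<\xi_{j-1},\xi_j\>}+t_j\xi_j,\qquad 1\le j\le n .
\end{equation}
\end{definition}

Let $v$ be any configuration and $\eta_0$ a null eigenvector of $c$ with positive eigenvalue. Put $\eta_j=\rho_j\eta_{j-1}$. Call $\eta_0$ \emph{admissible} if
\[
\<\eta_{j-1},v_j\>>0\quad(1\le j\le n),\qquad \<\eta_0,\eta_j\>>0\quad(1\le j\le n-1).
\]
In an extension $e$ is admissible, because $\rho_j\xi_{j-1}$ is a positive multiple of $\xi_j$.

Conversely, let $\eta_0$ be admissible. Put $\xi_j=\eta_j/\<\eta_0,\eta_j\>$ for $1\le j\le n-1$, and apply an isometry taking $\eta_0,\xi_1$ to $e,f$. Then $\xi_j=U(z_j)f$ for some $z_j\in N$. The equality $\eta_{j-1}+\eta_j=\<\eta_{j-1},v_j\>v_j$ shows that $v_j$ is a positive combination of $\xi_{j-1}$ and $\xi_j$, so $\<\xi_{j-1},\xi_j\>>0$. Hence $z_{j+1}-z_j=s_jd_j$ with $s_j>0$ and $d_j$ a point, and $v$ is an extension of $(d_j)$. We call $(d_j)$ the \emph{reduction} of $v$ along $\eta_0$. It lies canonically in $\eta_0^\perp/\eta_0\cong N$, depends continuously on $(v,\eta_0)$, and is unchanged by positive rescaling of $\eta_0$.

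\subsection{Transport matrices}

Attach to the sides of the polygon the isometries $h_1=E\,D(t_1^{-1})$, $h_n=U(z_{n-1})D(t_n)$ and, for $2\le j\le n-1$,
\begin{equation}\label{eq:h}
h_j=U(z_{j-1})\,L(d/s)\,D(s^2t_j)=U(z_j)\,E\,L(d/s)\,J\,D(t_j,\rho_d),
\end{equation}
where $d=d_{j-1}$ and $s=s_{j-1}$. The two expressions agree by \eqref{eq:tri}. We have $h_jo=v_j$, so $\rho_j=h_jJEh_j^{-1}$. The \emph{transport matrices} between the sides are $H_{ij}=Eh_i^{-1}h_j$. With this notation
\begin{equation}\label{eq:word}
\rho_{j_1}\cdots\rho_{j_{l-1}}h_{j_l}=h_{j_1}(JH_{j_1j_2})\cdots(JH_{j_{l-1}j_l}).
\end{equation}

\begin{lemma}\label{lm:c}
The Coxeter element of the extension is
\[
c=U(b)\,D(\lambda,c'),\qquad \lambda=(s_1\cdots s_{n-2}\,t_1\cdots t_n)^2,
\]
where $b$ is a nonempty linear combination, with positive coefficients, of points in the $\Gamma_{n-2}$-orbits of the $d_j$. In particular, the eigenvalues of $c$ are $\lambda^{\pm1}$ and those of $c'$.
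\end{lemma}

\begin{proof}
In $\rho_j=h_jJEh_j^{-1}$ use the second expression \eqref{eq:h} on the left and the first on the right. For $2\le j\le n-1$ this gives
\[
U(-z_j)\rho_jU(z_{j-1})=JE\,Q_j\,JE,\qquad Q_j=U(d/s)\,D(s^2t_j^2,\rho_d)\,U(d/s).
\]
Also $\rho_1=JE\,D(t_1^2)$ and $\rho_n=U(z_{n-1})D(t_n^2)JE\,U(-z_{n-1})$. Therefore
\[
c=U(z_{n-1})\,D(t_n^2)\,Q_{n-1}\cdots Q_2\,D(t_1^2).
\]
It remains to move all factors $D$ to the right.
\end{proof}

\section{The Fuchsian shadow}\label{s:shadow}

The formulas for an extension do not use the dimension of $N$. Apply them with the same $s,t$, with $N$ replaced by $V_1$ and every $d_j$ replaced by one point $\delta\in V_1$. We obtain points $p_1,\dots,p_n$ of the hyperbolic plane $\mathbb H^2\subset V_3$, where $\<p,p'\>=2\cosh\operatorname{dist}(p,p')$. We call them the \emph{shadow} of the extension and mark other shadow objects by a superscript $0$.

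The $p_j$ lie on the sides of an ideal $n$-gon $\Delta\subset\mathbb H^2$. The half-turn about $p_j$ exchanges the two half-planes bounded by the $j$th side. So the tiles $w\Delta$, $w\in\Gamma_n$, have disjoint interiors, and $\Gamma_n$ acts on $\mathbb H^2$ faithfully and discretely. This is the usual description of a hyperbolic disk with $n$ cone points by shear coordinates; cf.\ \cite[\S3.4]{Th}. For $\lambda=1$ the disk has a cusp. For $\lambda>1$ the tiles accumulate on the axis of $c^0$ from one side, and the completed disk is compact with geodesic boundary of length $\log\lambda$.

\begin{definition}
A set $\D$ of points of $N$ is \emph{spacelike} if $(d,d')\ge2$ and $\rho_dd'\in\D$ for all $d,d'\in\D$.
\end{definition}

Suppose that all $d_j$ lie in a spacelike set $\D$. Let $\SG\subset O(V_n)\times O(V_3)$ be the closed semigroup generated by the pairs
\[
\bigl(U(sd),U(s\delta)\bigr),\qquad \bigl(D(\tau,g),D(\tau)\bigr),\qquad (J,J),
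\]
where $s,\tau>0$, $d\in\D$, and $g$ is a product of half-turns about points of $\D$. We write $X\in\SG$ when the pair formed by $X$ and its shadow lies in $\SG$. The anti-involution $X^\dagger=EX^{-1}E$ permutes the generators, so it preserves $\SG$.

\begin{lemma}\label{lm:S}
\begin{itemize}
\item[(a)] If $X\in\SG$, then $(Xo)^\pm\ge(X^0o)^\pm>0$.
\item[(b)] $H_{ij}\in\SG$ for $i\ne j$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Consider the pairs $x=(x^+,\nu,x^-)\in V_n$, $y=(y^+,r\delta,y^-)\in V_3$ such that
\[
x^\pm\ge y^\pm\ge0,\qquad (\nu,d)\ge 2r\ge0\quad\text{for all }d\in\D .
\]
They form a closed set containing $(o,o)$. The generators $D$ and $J$ preserve it. The pair $(U(sd),U(s\delta))$ adds $s(\nu,d)+s^2x^-$ to $x^+$ and $2sr+s^2y^-$ to $y^+$. It adds $sx^-(d,d')\ge2sy^-$ to $(\nu,d')$, and $2sy^-$ to $2r$. So $\SG$ preserves the set. The last inequality in (a) is strict because $X^0o$ is a point of $V_3$.

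(b) By the definition of the $h_j$, we have $h_j=U(z_{j-1})X_j$ for $j\ge2$ and $h_i=U(z_i)EY_i$ for $i\le n-1$, with $X_j,Y_i\in\SG$. For $i<j$ we get
\[
H_{ij}=Y_i^\dagger\,U(z_{j-1}-z_i)\,X_j\in\SG,
\]
since $z_{j-1}-z_i=\sum_{k=i}^{j-2}s_kd_k$. Finally, $H_{ji}=H_{ij}^\dagger$.
\end{proof}

\begin{lemma}\label{lm:dom}
If the $d_j$ lie in a spacelike set, then for all $w\in\Gamma_n$ and all $i,j$
\begin{equation}\label{eq:dom}
\<v_i,wv_j\>\ge2\cosh\operatorname{dist}(p_i,wp_j),\qquad \<e,wv_j\>>0 .
\end{equation}
In particular, the union of the orbits $\Gamma_nv_j$ is a spacelike set in $V_n$.
\end{lemma}

\begin{proof}
Write $wv_j=\rho_{j_1}\cdots\rho_{j_{l-1}}v_{j_l}$ with consecutive indices distinct, and put $x=h_i^{-1}wv_j$. By \eqref{eq:word} and Lemma~\ref{lm:S}(b), $x\in\SG o$ if $j_1=i$, and $Ex\in\SG o$ otherwise. In both cases $x^\pm\ge(x^0)^\pm>0$. Now $\<v_i,wv_j\>=x^++x^-$, and for $i=1$ the number $x^-$ is a positive multiple of $\<e,wv_j\>$.
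\end{proof}

\section{The positive component of $\A_n$}\label{s:A}

\subsection{Positive configurations}

\begin{definition}
For $n=1$ every configuration is \emph{positive}. For $n=2$ a configuration is positive if $a_{12}\ge2$. For $n\ge3$ it is positive if it is isometric to an extension of a positive configuration with $\lambda\ge\lambda_1(c')$. We denote by $\T_n$ the set of matrices of positive configurations.
\end{definition}

By Lemma~\ref{lm:c}, $\T_n\subset\A_n^+$ and $\lambda=\lambda_1(c)$. The orbits of the points of a positive configuration form a spacelike set. For $n\le2$ this holds because they lie on one connected component of the set of points. For larger $n$ it follows by induction from Lemma~\ref{lm:dom}. So \eqref{eq:dom} holds for all positive configurations with $n\ge3$.

\begin{lemma}\label{lm:reg}
Let $v$ be a positive configuration and $W$ its linear span.
\begin{itemize}
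\item[(a)] Either $W=V_n$, or $n$ is even and $W$ is a nondegenerate hyperplane.
\item[(b)] The kernel of $c-\lambda_1$ on $W$ is spanned by a vector $u$ with $\<u,wv_j\>>0$ for all $w$ and $j$.
\item[(c)] For $n\ge3$ one can take $u=e$, and every null eigenvector of $c$ in $V_n$ with eigenvalue $\lambda_1$ is a multiple of $e$.
\end{itemize}
\end{lemma}

\begin{proof}
If $n=1$, or if $n=2$ and $a_{12}=2$, then $W=\RR v_1$ and $u=v_1$. If $n=2$ and $a_{12}>2$, then $c$ is a nontrivial boost of $V_2$ and $u$ is a null eigenvector.

Let $n\ge3$, let $W'$ and $u'$ correspond to $(d_j)$, and put $\widehat W=\RR e\oplus W'\oplus\RR f$. This space is nondegenerate and is spanned by the $\xi_j$. The vector $b$ of Lemma~\ref{lm:c} satisfies $(u',b)>0$.

Suppose that $x=(x^+,\nu,x^-)\in\widehat W$ and $cx=\lambda x$. If $x^-\ne0$, then $\lambda=1$, so $c'u'=u'$ and $(c'-1)\nu=-x^-b$. Pairing with $u'$ gives $(u',b)=0$, a contradiction. So $x^-=0$, $c'\nu=\lambda\nu$ and $(\nu,b)=0$. Since $\lambda\ge\lambda_1(c')$, we get $\nu\in\RR u'$, and hence $\nu=0$. Thus $x\in\RR e$.

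Now let $x\in\widehat W$ be orthogonal to all $v_j$. Then $\rho_jx=-x$, so $\<x,\eta_j\>=(-1)^j\<x,e\>$, where $\eta_0=e$ and $\eta_n=\lambda e$. If $\<x,e\>\ne0$, then $n$ is even, $\lambda=1$ and $cx=x$. This gives $x\in\RR e$, contradicting $\<x,e\>\neq0$. So $x$ is orthogonal to all $\xi_j$, and $x=0$. Hence $W=\widehat W$. This proves (a), and (b) follows from \eqref{eq:dom}. Part (c) holds because $W^\perp$ contains no nonzero null vector.
\end{proof}

By (a), $\operatorname{rank}(\bA+\bA^\TT)\ge n-1$ on $\T_n$. So any configuration with matrix in $\T_n$ spans a nondegenerate subspace of $V_n$. By Witt's theorem it is determined by its matrix up to isometry, and in particular it is positive.

\subsection{Cluster variables}\label{ss:cluster}

We recall the parametrization of \cite{ChSh1}, in the form given in \cite{CSH}, at $q=1$. Consider the planar network with vertices $(r,p)$, $1\le p\le r\le n$, where $r$ is the row and $p$ the column. Its edges go left, $(r,p)\to(r,p-1)$, and down, $(r,p)\to(r+1,p)$. The source $j$ enters at $(j,j)$. The sink $k'$ ends row $k$, and the sink $k''$ ends column $k$. Every face carries a variable, and the weight of a path is the product of the variables on its right. Then
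\begin{equation}\label{eq:net}
a_{ij}=\sum_k\ \sum_{\pi:\,i\to k'}\ \sum_{\pi':\,j\to k''}\operatorname{wt}(\pi)\operatorname{wt}(\pi').
\end{equation}
After imposing $a_{ii}=1$, the entries depend on $n(n-1)/2$ \emph{cluster variables}. These are the inner faces and, for $1\le i\le n-1$, the product of the face between $i',(i+1)'$ with the face between $i'',(i+1)''$. We obtain a map $\Psi:\RR_{>0}^{n(n-1)/2}\to\A_n$, about which we use two facts.
\begin{itemize}
\item $\Psi$ is Poisson for a log-canonical bracket on the cluster variables \cite{ChSh1}.
\item On its image, the eigenvalues of $(-1)^{n-1}\bA\bA^{-\TT}$ are $(C_i\cdots C_m)^{\pm1}$ for $1\le i\le m$, together with $1$ for odd $n$. Here $C_1,\dots,C_m$ are independent monomials in the cluster variables \cite[Theorem~4.1]{CSH}.
\end{itemize}

The generator $\beta_j$ of the braid group $\mathrm{Br}_n$ replaces $(v_j,v_{j+1})$ by $(\rho_jv_{j+1},v_j)$. On matrices this is the usual braid-group action on $\A_n$.

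\begin{theorem}\label{th:A}
Let $n\ge3$.
\begin{itemize}
\item[(a)] $\T_n$ is closed in $\A_n$ and is a connected component of $\A_n^+$. There is a homeomorphism
\[
\T_n\cong\{\lambda_1\ge\dots\ge\lambda_m\ge1\}\times\RR^{n(n-1)/2-m}
\]
whose first component is the spectrum of $c$.
\item[(b)] For every $\bA\in\T_n$, the representation $\Gamma_n\to O(V_n)$ is discrete and faithful.
\item[(c)] $\mathrm{Br}_n$ preserves $\T_n$. Its quotient by the center acts properly discontinuously on every fiber of the spectrum map.
\item[(d)] $\T_n$ is the image of $\Psi$.
\end{itemize}
\end{theorem}

\begin{proof}
(a) The statement holds for $n=1,2$, since $\A_2^+=\{|a_{12}|\ge2\}$. Let $n\ge3$ and argue by induction. Rescaling $e$, we normalize $t_1=1$. Then $\T_n$ is the image of the continuous map
\[
\Phi:\bigl\{(\bA',s,t)\in\T_{n-2}\times\RR_{>0}^{2n-3}\bigm|\lambda\ge\lambda_1(c')\bigr\}\to\A_n .
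\]

\emph{$\Phi$ is injective.} The matrix determines $v$ up to isometry. Lemma~\ref{lm:reg}(c) and the condition $\<e,v_1\>=1$ determine $e$. Reduction along $e$ recovers $\bA',s,t$.

\emph{$\Phi$ is proper.} Put $\zeta_j=t_j\xi_j$ and $q_{ij}=\<\zeta_i,\zeta_j\>$, with indices modulo $n$. All $(d_i,d_j)$ are positive, so all $q_{ij}$ are nonnegative. From $v_j=\zeta_{j-1}/q_{j-1,j}+\zeta_j$ we get
\[
\<v_i,v_j\>\ge q_{ij},\qquad \<v_j,v_{j+1}\>\ge1/q_{j,j+1}.
\]
Suppose $\bA$ stays bounded. Then all $q_{ij}$ and $1/q_{j,j+1}$ are bounded. Since $t_n=q_{n1}$ and $t_j=q_{nj}/t_n$ for $j<n$, all $t_j$ are bounded above, and $t_n,t_{n-1}$ are bounded away from zero. For $2\le j\le n-2$ we have $q_{1,j+1}\ge t_{j+1}s_j^2=q_{j,j+1}/t_j$, so $t_j$ is bounded away from zero too. Hence $s_j^2=q_{j,j+1}/(t_jt_{j+1})$ stays in a compact subset of $\RR_{>0}$. Finally, $q_{1,n-1}\ge t_{n-1}s_is_j(d_i,d_j)$ for $i\ne j$, so $\bA'$ is bounded in the closed set $\T_{n-2}$.

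Thus $\T_n$ is closed and $\Phi$ is a homeomorphism onto it. Using $\lambda$ as a coordinate in place of $t_n$ gives the product decomposition. In particular, $\T_n$ is connected.

\emph{$\T_n$ is open in $\A_n^+$.} Let $\bA_k\in\A_n^+$ converge to the matrix $\bA$ of a positive configuration $v$. We first realize $\bA_k$ by configurations $v^k\to v$. This is clear if $v$ is a basis. Otherwise $n$ is even and $n-1$ of the $v_j$ span a nondegenerate hyperplane. Realize these $n-1$ vectors first. The projection of the last vector to their span is then prescribed, and so is the square of its normal component, which is a ratio of Gram determinants tending to zero. This square can be attained because
\[
\det(\bA_k+\bA_k^\TT)=\prod_{i=1}^m(2-\lambda_i-\lambda_i^{-1})
\]
is zero or has the sign $(-1)^m$ of the discriminant of $V_n$.

For large $k$, the Coxeter element $c_k$ of $v^k$ has a null eigenvector $e_k$ with eigenvalue $\lambda_1(c_k)$. Indeed, if $\lambda_1(c_k)>1$, any such eigenvector is null. Otherwise $c_k\ne1$ is unipotent, and we take $e_k\in\ker(c_k-1)\cap\operatorname{im}(c_k-1)$. By Lemma~\ref{lm:reg}(c) we can rescale so that $e_k\to e$. Then $e_k$ is admissible for large $k$. By Lemma~\ref{lm:c} the matrices of the reductions lie in $\A_{n-2}^+$. They converge to $\bA'$, so by induction they eventually lie in $\T_{n-2}$. Hence $\bA_k\in\T_n$.

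(b) The shadow action is discrete and faithful. By \eqref{eq:dom}, $\<v_1,wv_1\>\to\infty$ as $w\to\infty$ in $\Gamma_n$. So the image is discrete and the kernel is finite. The group $\Gamma_n$ has no nontrivial finite normal subgroup.

(c) By \eqref{eq:dom}, $a_{j,j+1}>2$, so $v_j$ and $v_{j+1}$ lie on one branch of a hyperbola in the plane that they span. Slide both points along it by the boosts of this plane. This does not change $\rho_{j+1}\rho_j$, and it leads to $(\rho_jv_{j+1},v_j)$. Sliding in the other direction gives $\beta_j^{-1}$. Thus $\beta_j^{\pm1}\bA$ is joined to $\bA$ by a path in $\A_n^+$, and lies in $\T_n$ by (a).

Let $K$ be a compact subset of a fiber. Its shadows form a compact family of hyperbolic structures with a fixed boundary length or with a cusp, so they are uniformly bi-Lipschitz equivalent. A braid $\beta$ replaces $v_j$ by $w_jv_{\pi(j)}$, where $w_j\in\Gamma_n$ and the permutation $\pi$ depend only on $\beta$. If $\beta K$ meets $K$, then \eqref{eq:dom} leaves finitely many possibilities for the elements $w_1^{-1}w_j$. So the automorphism $\gamma_j\mapsto w_j\gamma_{\pi(j)}w_j^{-1}$ lies in one of finitely many outer classes. The action of $\mathrm{Br}_n$ on $\Gamma_n$ is faithful \cite{BH}. It fixes $c$, whose centralizer is $\<c\>$, and the full twist acts as conjugation by $c^{\pm1}$. Hence only central braids act by inner automorphisms, and (c) follows.

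(d) \emph{The matrix $\bA_*$ with $a_{ij}=\binom n{j-i}$ lies in $\T_n$.} Let $F\subset\T_n$ be the fiber on which $c$ is unipotent. By (a), it is contractible and is a component of a real algebraic set. Applying $\beta_1,\dots,\beta_{n-1}$ in turn takes $v$ to $\rho_1(v_2,\dots,v_n,v_1)$. So this braid acts on $F$ by permuting the coordinates $a_{ij}$. The intersection of $F$ with a large ball $\sum a_{ij}^2\le r^2$ is an invariant compact polyhedron. It is a deformation retract of $F$, by the conic structure of semialgebraic sets at infinity. Lefschetz's theorem gives a fixed point, that is, a matrix in $F$ with $a_{ij}=\alpha_{j-i}$ and $\alpha_k=\alpha_{n-k}$.

Equip $\RR^n$ with the form $\bA+\bA^\TT$ of this matrix. Let $M$ be the cyclic shift $\epsilon_j\mapsto\epsilon_{j+1}$ of the standard basis followed by the half-turn about $\epsilon_1$. Then $M\epsilon_j=\alpha_j\epsilon_1-\epsilon_{j+1}$ for $j<n$, and $M\epsilon_n=\epsilon_1$. Hence
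\[
\det(x+M)=x^n+\alpha_1x^{n-1}+\dots+\alpha_{n-1}x+1 .
\]
The quotient of $\RR^n$ by the radical is $W$, and $M^n=c^{-1}$ on $W$. By Lemma~\ref{lm:reg}(b), $c$ has only one eigenline in $W\otimes\mathbb C$. So $M$ has a single eigenvalue $\pm1$ on $W$. If the radical is nonzero, then it is a line and $n$ is even, and $\det M=1$ forces the same eigenvalue on it. Since $\operatorname{tr}M=\alpha_1>0$, the eigenvalue is $1$. Thus $\alpha_k=\binom nk$.

\emph{The image of $\Psi$ lies in $\T_n$.} When all face variables equal $1$, formula \eqref{eq:net} gives
\[
a_{ij}=\sum_k\binom{k-1}{i-1}\binom{n-k}{n-j}=\binom n{j-i}.
\]
So the image is a connected subset of $\A_n^+$ containing $\bA_*$, and (a) applies.

\emph{$\Psi$ is proper.} Each $a_{i,i+1}$ is a sum of $n$ monomials. For $p\le i$ there is one in which $\pi$ follows row $i$, steps down in column $p$ and follows row $i+1$, while $\pi'$ is column $i+1$. Multiply it by the following two monomials:
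\begin{itemize}
\item the one in $a_{pi}$ where $\pi$ turns from column $p$ into row $i$, and $\pi'$ is column $i$;
\item the one in $a_{p,i+1}$ where $\pi$ is row $p$, and $\pi'$ turns from row $i+1$ into column $p$.
\end{itemize}
Together the six paths use the same edges as the rows and columns numbered $p,i,i+1$. So the product is $a_{pp}a_{ii}a_{i+1,i+1}=1$. The other $n-i$ monomials are treated in the same way, with rows and columns exchanged. If $\bA$ is bounded, all monomials of the $a_{i,i+1}$ are therefore bounded above and away from zero. Every cluster variable is a ratio of two such monomials, which proves properness.

\emph{$\Psi$ is onto $\T_n$.} Consider a fiber of $\T_n$ with $\lambda_1>\dots>\lambda_m>1$. It meets the image, because the $C_i$ take arbitrary positive values. The symplectic leaves are the components of the groupoid orbits \cite{Bondal}. In this fiber they have dimension $n(n-1)/2-m$, because the stabilizer of $\bA$ is the centralizer of $c$ in $O(V_n)$, of dimension $m$. The image of a Poisson map contains a neighborhood of each of its points in the leaf through that point. By (a) and invariance of domain, the image meets the fiber in an open set. The image is also closed, so it contains the whole fiber. Such fibers are dense in $\T_n$.
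\end{proof}

The reflection group of $\bA+\bA^\TT$, which is the monodromy group of \cite{Dub}, has the same matrix coefficients $\<v_i,wv_j\>$ up to sign. So it too is discrete and isomorphic to $\Gamma_n$ for all $\bA\in\T_n$.

\begin{corollary}
For $n\ge3$, the group $\mathrm{Br}_n$ acts freely on the mutations, taken up to shifts, of Beilinson's exceptional collection on $\mathbb P^{n-1}$.
\end{corollary}

\begin{proof}
The collection $\Omega^{n-1}(n-1),\dots,\Omega^1(1),\mathcal O$ has Euler matrix $\bA_*$. A braid fixing it up to shifts fixes $\bA_*$ up to signs, hence exactly, since all entries remain positive. By Theorem~\ref{th:A}(c) the stabilizer is finite modulo the center. It meets the center trivially, because the full twist acts as a twist by $\mathcal O(\pm n)$ \cite{BoP}. So it is finite, and $\mathrm{Br}_n$ has no torsion.
\end{proof}

\section{The positive component of the groupoid}\label{s:M}

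\subsection{Opposite pairs}

Let $\widetilde\Gamma_n$ be a second copy of $\Gamma_n$, and put $\Pi_n=\Gamma_n*_{\<c\>}\widetilde\Gamma_n$. This is the fundamental group of the sphere with $2n$ cone points of order two. It contains the group of the closed surface of genus $n-1$ with index two.

Let $\R_n$ be the space of pairs $(v,\tilde v)$ of configurations with the same Coxeter element. Each pair defines a representation $\Pi_n\to O(V_n)$. If $v$ and $\tilde v$ are bases and $\tilde v_i=\sum_jB_{ij}v_j$, then by \eqref{eq:cox} the Coxeter elements agree exactly when $\widetilde\bA=B\bA B^\TT$. So pairs of bases, up to isometry, are the elements of $\mathcal M$ for which $\bA+\bA^\TT$ has the signature of $V_n$.

\begin{definition}\label{df:opp}
For $n\le2$, a pair in $\R_n$ is \emph{opposite} if all its points lie on one connected component of the set of points. For $n\ge3$, a pair is opposite if some vector $e$, with $ce=\lambda e$, is admissible for both $v$ and $\tilde v$, and the reductions $d,\tilde d$ along $e$ satisfy:
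\begin{itemize}
\item $(d,-\tilde d)$ is an opposite pair in $e^\perp/e$;
\item $\lambda>\lambda_1(c')$.
\end{itemize}
We denote by $\G_n$ the space of opposite pairs modulo $O(V_n)$.
\end{definition}

By induction, both members of an opposite pair are positive. For $n=3$ the minus sign says that the two ideal triangles lie on opposite sides of the axis of $c$.

An opposite pair with $n\ge3$ has the following normal form. The eigenvalues $\lambda^{\pm1}$ are simple, so we can take for $f$ the eigenvector with eigenvalue $\lambda^{-1}$. Then $c=D(\lambda,c')$. Put $v^*=E\tilde v$ and $d^*=-\tilde d$. There is $z\in N$ such that $U(-z)v$ is an extension of $d$, with some parameters $s,t$. Lemma~\ref{lm:c} gives $b=\lambda c'z-z$, that is,
\begin{equation}\label{eq:z}
z=\sum_{k\ge1}(\lambda c')^{-k}b .
\end{equation}
The series converges because $\lambda>\lambda_1(c')$. In the same way, $U(-z^*)v^*$ is an extension of $d^*$ with parameters $s^*,t^*$.

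Conversely, these formulas produce an opposite pair from any opposite pair $(d,d^*)$ and any parameters with $\lambda=\lambda^*>\lambda_1(c')$. There are $4n-4$ parameters, subject to one equation and to the normalization $t_1=1$. So we have a homeomorphism
\begin{equation}\label{eq:G}
\G_n\cong\G_{n-2}\times\RR^{4n-6}.
\end{equation}

The same construction in $V_3$, with all $d_j$ and $d_j^*$ equal to $\delta$, gives the \emph{shadow} of the pair. Its two halves are compact hyperbolic disks with cone points. They have the same boundary holonomy $D(\lambda)$ and lie on opposite sides of its axis $\ell$. They glue to a closed hyperbolic orbifold, so $\Pi_n$ acts on $\mathbb H^2$ faithfully, discretely and cocompactly.

\begin{lemma}\label{lm:dom2}
Let $(v,\tilde v)$ be an opposite pair with $n\ge3$. If $x,x'$ are among its $2n$ points, then
\begin{equation}\label{eq:dom2}
\<x,wx'\>\ge2\cosh\operatorname{dist}(x^0,wx'^{\,0})\qquad\text{for all }w\in\Pi_n .
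\end{equation}
\end{lemma}

\begin{proof}
Let $\D$ be the union of the $\Pi_{n-2}$-orbits of all $d_j$ and $d_j^*$. It is spacelike: this is clear for $n-2\le2$ and holds by induction otherwise. Form $\SG$ with this $\D$. Then $c^{\pm1}\in\SG$. By \eqref{eq:z} and Lemma~\ref{lm:c}, $U(z)$ and $U(z^*)$ lie in the closed semigroup $\SG$. Replace every $h_j$ by $U(z)h_j$. Then $h_jo=v_j$, the $H_{ij}$ are unchanged, and $h_n\in\SG$. We claim that
\begin{equation}\label{eq:claims}
wv_j\in\SG o\quad(w\in\Gamma_n),\qquad wE\in\SG\quad(w\in\Gamma_n\setminus\<c\>).
\end{equation}

For large $k$ the reduced word for $c^kw$ is long and begins with $\gamma_n$. So $c^kwv_j\in\SG o$ by \eqref{eq:word}, which gives the first claim. If $w\notin\<c\>$, the rays $(c^{-k})_{k\ge0}$ and $(wc^{-k})_{k\ge0}$ tend to different ends of the Cayley tree. So the double coset $\<c\>w\<c\>$ contains a reduced word $y=\gamma_{j_1}\cdots\gamma_{j_l}$ with $j_1=j_l=n$. By \eqref{eq:word},
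\begin{equation}\label{eq:X}
yE=h_n\,(JH_{j_1j_2})\cdots(JH_{j_{l-1}j_l})\,(Jh_n^\dagger)\in\SG .
\end{equation}
Since $c$ commutes with $E$, the second claim follows.

The same claims hold for $v^*$. An element of $\widetilde\Gamma_n$ acts as $Ew^*E$, where $w^*$ is its action through $v^*$. By symmetry assume $x=v_i$. Write $w$ as an alternating product of elements of the two factors, and absorb the last element into $x'$ if it belongs to the same half as $x'$. Either we are in the situation of Lemma~\ref{lm:dom}, or
\[
wx'=w_0\,E\,(w_1^*E)(w_2E)(w_3^*E)\cdots x''.
\]
Here $w_0\in\Gamma_n$, the remaining $w_k$ (possibly none) lie outside $\<c\>$, and $x''$ lies in the orbit of some $v_j$ or $v_j^*$ under its own half. By \eqref{eq:claims}, $wx'=w_0EXo$ and $w_0^{-1}v_i=Yo$ with $X,Y\in\SG$. Hence
\[
\<v_i,wx'\>=\<Yo,EXo\>=\<o,Y^\dagger Xo\>,
\]
and Lemma~\ref{lm:S}(a) applies.
\end{proof}

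\subsection{The main theorem}

A representation of a finitely generated group is \emph{projective Anosov} if the two largest singular values of every element $w$ satisfy $\sigma_2/\sigma_1\le K\theta^{|w|}$, with constants $K$ and $\theta<1$. Here $|w|$ is the word length. By \cite{KLP,BPS}, this agrees with the definition originating in \cite{Lab}.

\begin{theorem}\label{th:M}
Let $n\ge3$.
\begin{itemize}
\item[(a)] $\G_n$ is a connected component of $\operatorname{Hom}(\Pi_n,O(V_n))/O(V_n)$, homeomorphic to $\RR^{n(n-1)}$.
\item[(b)] Every representation in $\G_n$ is discrete, faithful and projective Anosov.
\item[(c)] The Zariski closure of its image contains $SO(V_n)$ if $n$ is odd, and also if $n$ is even and $\lambda_m>1$.
\item[(d)] For $n\ge6$, its restriction to a surface subgroup of finite index is never $\Theta$-positive.
\end{itemize}
\end{theorem}

\begin{proof}
(a) We show by induction that the opposite pairs form an open and closed subset of $\R_n$. This is clear for $n\le2$.

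\emph{Openness.} Near an opposite pair, $c$ still has a simple eigenvalue $\lambda>1$ that exceeds all the others in modulus. Its eigenvector is null, varies continuously, and remains admissible for both configurations. By Lemma~\ref{lm:c}, the Coxeter element of either reduction is the map induced by $c$ on $e^\perp/e$. So $(d,-\tilde d)$ stays in $\R_{n-2}$, and remains opposite by induction.

\emph{Closedness.} Let opposite pairs with vectors $e_k$ converge to $(v,\tilde v)$. By Theorem~\ref{th:A}(a), $v$ and $\tilde v$ are positive. After positive rescaling and passing to a subsequence, $e_k\to e\ne0$. Then $e$ is a null eigenvector with eigenvalue $\lambda=\lambda_1(c)$, and $\<e,v_1\>\ge0$, $\<e,\tilde v_1\>\ge0$. By Lemma~\ref{lm:reg}(c), it is admissible for both $v$ and $\tilde v$. So the reductions converge, and $(d,-\tilde d)$ is opposite by induction. It remains to exclude $\lambda=\lambda_1(c')$.

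There is an eigenvector $u'$ of $c'$ with eigenvalue $\lambda_1(c')$ which pairs positively with the $\Gamma_{n-2}$-orbits of the $d_j$ and with the $\widetilde\Gamma_{n-2}$-orbits of the $-\tilde d_j$. For $n-2\ge3$, take the common admissible vector and use \eqref{eq:dom}. For $n-2\le2$, take an eigenvector in the closed cone over the component containing all these points.

Suppose $\lambda=\lambda_1(c')$, and let $x\in e^\perp$ be a lift of $u'$. Then $(c-\lambda)x=\kappa e$, and $\kappa$ does not depend on the lift. Lemma~\ref{lm:c} applied to $v$ gives $\kappa=\lambda(u',b)>0$. Applied to $\tilde v$, it gives $\kappa=\lambda(u',\tilde b)<0$. This contradiction proves closedness.

The representations sending all $2n$ generators to half-turns form an open and closed subset of $\operatorname{Hom}(\Pi_n,O(V_n))$. The space $\R_n$ is a finite covering of this subset, with deck group given by changes of sign of the points. So the image of the opposite pairs is open and closed. By \eqref{eq:dom2}, the points of an opposite pair have positive inner products, so the representation determines the pair up to a global sign. Thus $\G_n$ is an open and closed subset of the space of conjugacy classes.

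Finally, $\G_1$ is a point. The space $\G_2$ consists of quadruples on a line with $x_2-x_1=\tilde x_2-\tilde x_1$, up to isometry, so $\G_2=\RR^2/\pm1\cong\RR^2$. Now \eqref{eq:G} gives $\G_n\cong\RR^{n(n-1)}$.

(b) By \eqref{eq:dom2}, $\<v_1,wv_1\>$ grows exponentially in $|w|$. So the image is discrete and the kernel is finite, hence trivial. The Anosov property is proved in Section~\ref{s:anosov}.

(c) In these cases $v$ is a basis by \eqref{eq:cox}. Since $a_{ij}>2$, the map $\rho_i\rho_j$ is a nontrivial boost of the plane spanned by $v_i,v_j$ and is the identity on its orthogonal complement. So the Lie algebra of the Zariski closure contains all $v_i\wedge v_j$, and these span $\mathfrak{so}(V_n)$.

(d) For $3\le p\le q$, a $\Theta$-positive representation of a closed surface group in $SO(p,q)$ is Anosov with respect to the stabilizer of an isotropic $2$-plane \cite{GLW,BP}. So every nontrivial element has at least two eigenvalues of modulus greater than $1$. But a subgroup of finite index contains a nontrivial power of $\gamma_1\gamma_2$, which has only one such eigenvalue.
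\end{proof}

\begin{remark}
The mapping class group of the sphere with $2n$ marked points preserves $\G_n$. Indeed, it is generated by the braid moves on neighboring points of $(v_1,\dots,v_n,\tilde v_n,\dots,\tilde v_1)$. Their inner products exceed $2$ by \eqref{eq:dom2}, so the sliding from the proof of Theorem~\ref{th:A}(c) realizes each move by a path in $\R_n$. Thus $\G_n$ does not depend on the curve chosen to split the cone points into two equal groups.
\end{remark}

\section{The Anosov property}\label{s:anosov}

We keep the notation of the proof of Lemma~\ref{lm:dom2}. The span $W'$ of $\D$ is nondegenerate by Lemma~\ref{lm:reg}(a). The group acts by $\pm1$ on the orthogonal complement of $W=\RR e\oplus W'\oplus\RR f$, and $\sigma_1$ grows exponentially. So it suffices to work in $W$.

\subsection{An invariant cone}

Put
\[
C'=\{\nu\in W'\mid(\nu,d)\ge0\text{ for all }d\in\D\},\qquad C=\{x\in W\mid x^\pm\ge0,\ \nu\in C'\}.
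\]
Since $\D\subset C'$ spans $W'$, both cones have interior points and contain no line. The semigroup $\SG$ preserves $C$. Let $d\in\D$. The cone $C'$ is invariant under $\rho_d$, and $\nu+\rho_d\nu=(\nu,d)d$. It follows that $(\nu,d)>0$ for all $\nu\in C'\setminus0$, and that $d$ is interior to $C'$.

Call a map \emph{strict} if it sends $C\setminus0$ into the interior of $C$. Let $b,b'$ be positive combinations, finite or convergent, of points of $\D$. Then $U(b)$ sends $C\setminus0$ into $C\cap\{x^+>0\}$, and $L(b')$ sends this set into the interior. So $L(b')U(b)$ is strict, and so is $U(b')L(b)$.

Any finite product of $U(z)$, $U(z^*)$ and generators of $\SG$ can be rewritten as a product of such maps $U(b)$ and $L(b)$, followed by $D(\tau,g)$ or $D(\tau,g)J$. If $U$ and $L$ both occur, the product is strict. Otherwise its shadow sends $\ell$ to a geodesic sharing an endpoint with $\ell$. We conclude:
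\begin{itemize}
\item[$(*)$] such a product $X$ is strict if $\ell$ and $X^0\ell$ have no common endpoint.
\end{itemize}

\subsection{Decomposing a word}

Up to factors $E$ at the ends, every $w\in\Pi_n$ acts as a product of powers of $c$ and of maps $yE$ of the form \eqref{eq:X}, built from $v$ or $v^*$. Choose each $y$ to be a shortest word in its double coset among those that begin and end with $\gamma_n$. Then $y$ does not begin with $c\gamma_n$ and does not end with $\gamma_nc^{-1}$.

The shadows of the partial products in \eqref{eq:X} send $\ell$ to geodesics $\ell_0=\ell,\ \ell_1,\dots,\ell_l,\ \ell_{l+1}=y\ell$. Here $\ell_1,\dots,\ell_l$ are the sides crossed on the way from $\Delta$ to $y\Delta$, and each of them separates the earlier geodesics from the later ones. Each factor of \eqref{eq:X} is a step from one geodesic to the next. Call a \emph{fan} a maximal string of steps whose geodesics share an endpoint. By $(*)$, a string of steps that is not contained in one fan is strict.

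By the choice of $y$, the fans containing the first and the last step have at most $n$ steps. They are different fans, because distinct lifts of a closed geodesic share no endpoint. Within a fan the indices $j_a$ increase by $1$ modulo $n$ at every step, or decrease by $1$ at every step. In each fan with at least $n+2$ steps, set aside the first step and between $1$ and $n$ last steps, so that the number of remaining steps is divisible by $n$. What remains is a power $R^k$, where $R\in\SG$ is one of finitely many conjugates of $c^{\pm1}$.

Each complementary string is not contained in one fan, and has no $n+2$ consecutive steps in one fan. So it can be cut into strict blocks of at most $2n+3$ steps. Multiplying on both sides by fixed strict maps changes singular values by bounded factors. We may therefore replace $w$ by a product
\begin{equation}\label{eq:dec}
g=F_0R_1^{k_1}F_1\cdots R_r^{k_r}F_r\,F,\qquad k_i\ge0,\qquad \sum_i(k_i+1)\ge\varepsilon|w| .
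\end{equation}
Here $F$ and the $F_i$ belong to a finite set of strict maps, and the $R_i$ belong to a finite set of conjugates of $c^{\pm1}$ that preserve $C$. These sets and the constant $\varepsilon>0$ do not depend on $w$.

\subsection{Contraction}

We use Birkhoff's theorem \cite{Bir}: a linear map preserving $C$ does not expand the Hilbert metric, and it contracts this metric by the factor $\tanh(a/4)$ if the image of $C$ has diameter $a$.

Each $R_i$ has the simple dominant eigenvalue $\lambda$. By the Perron--Frobenius theorem, its eigenvector lies in $C$ and its left eigenvector is positive on the interior of $C$. So $\lambda^{-k}F_{i-1}R_i^kF_i$ converges exponentially fast, as $k\to\infty$, to a strict map of rank one. Hence the diameter of $F_{i-1}R_i^kF_i(C)$ is finite for every $k$ and decays exponentially. There is thus a uniform $\theta<1$ such that this map contracts by the factor $\theta^{k+1}$.

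For indices $i$ of a fixed parity these triples do not overlap in \eqref{eq:dec}. One of the two parities carries at least half of $\sum(k_i+1)$. Since $F(C)$ has finite diameter, $g(C)$ has diameter $O(\theta^{\varepsilon|w|/2})$ in the Hilbert metric, and hence in the angular metric.

Fix a basis $x_1,x_2,\dots$ of $W$ inside $C$. Then $\|gx_a\wedge gx_b\|=O(\theta^{\varepsilon|w|/2})\|g\|^2$ for all $a,b$. Therefore
\[
\sigma_1\sigma_2=\|\Lambda^2g\|=O(\theta^{\varepsilon|w|/2})\,\sigma_1^2 .
\]
This finishes the proof of Theorem~\ref{th:M}.\qed

\section{Concluding remarks}\label{s:conclusion}

The space $\G_3$ is the Teichm\"uller space of the closed surface of genus two, in agreement with \cite{ChSh2}. For larger $n$, Theorem~\ref{th:M} gives the groupoid a geometric meaning without any rank condition. All of $\G_n$ lies in $\mathcal M$ for odd $n$, and its open dense part $\lambda_m>1$ does so for even $n$.

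We leave two questions open. First, we expect that the positive cluster chart on $\mathcal M$ constructed in \cite{ChSh2} parametrizes this part of $\G_n$, but we have proved the corresponding statement only for $\A_n$. Second, the inductive step suggests an extension to every closed orientable orbifold of genus $g$ with $k$ cone points of order two, where it would replace $k$ by the number $k+4g-4$ of ideal triangles. Our proof of closedness uses Gram matrices and would have to be modified in that generality.

\begin{thebibliography}{99}
\footnotesize\itemsep=0pt

\bibitem{AGRW} D.~Alessandrini, O.~Guichard, E.~Rogozinnikov, and A.~Wienhard, {\it Noncommutative coordinates for symplectic representations}, arXiv:1911.08014.

\bibitem{ALS} D.~Alessandrini, G.-S.~Lee, and F.~Schaffhauser, {\it Hitchin components for orbifolds}, arXiv:1811.05366.

\bibitem{BK} J.~Beyrer and F.~Kassel, {\it $\mathbb H^{p,q}$-convex cocompactness and higher higher Teichm\"uller spaces}, arXiv:2305.15031.

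\bibitem{BP} J.~Beyrer and B.~Pozzetti, {\it Positive surface group representations in $PO(p,q)$}, arXiv:2106.14725.

\bibitem{Bir} G.~Birkhoff, {\it Extensions of Jentzsch's theorem}, Trans. Amer. Math. Soc. {\bf 85} (1957) 219--227.

\bibitem{BH} J.~Birman and H.~Hilden, {\it On isotopies of homeomorphisms of Riemann surfaces}, Ann. of Math. {\bf 97} (1973) 424--439.

\bibitem{BPS} J.~Bochi, R.~Potrie, and A.~Sambarino, {\it Anosov representations and dominated splittings}, J. Eur. Math. Soc. {\bf 21} (2019) 3343--3414.

\bibitem{Bondal} A.~Bondal, {\it A symplectic groupoid of triangular bilinear forms and the braid group}, Izv. Math. {\bf 68} (2004) 659--708.

\bibitem{BoP} A.~Bondal and A.~Polishchuk, {\it Homological properties of associative algebras: the method of helices}, Russian Acad. Sci. Izv. Math. {\bf 42} (1994) 219--260.

\bibitem{geom} E.~Brodsky, L.~Chekhov, P.~Dangwal, S.~Hamlin, X.~Lian, M.~Shapiro, S.~Sottile, and J.~Zhan, {\it Geometric leaves of symplectic groupoids}, arXiv:2410.22620.

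\bibitem{BDL} S.~Bronstein, C.~Davalo, and Q.~Li, {\it Anosov representations from cyclic Higgs bundles}, arXiv:2611.14302.

\bibitem{BIW} M.~Burger, A.~Iozzi, and A.~Wienhard, {\it Surface group representations with maximal Toledo invariant}, Ann. of Math. {\bf 172} (2010) 517--566.

\bibitem{ChF} L.~Chekhov and V.~Fock, {\it Observables in 3d gravity and geodesic algebras}, Czech. J. Phys. {\bf 50} (2000) 1201--1208.

\bibitem{ChM} L.~Chekhov and M.~Mazzocco, {\it Teichm\"uller spaces as degenerated symplectic leaves in Dubrovin--Ugaglia Poisson manifolds}, arXiv:1105.4501.

\bibitem{ChSh1} L.~Chekhov and M.~Shapiro, {\it Darboux coordinates for symplectic groupoid and cluster algebras}, arXiv:2003.07499.

\bibitem{ChSh2} L.~Chekhov and M.~Shapiro, {\it Symplectic groupoid and cluster algebras}, arXiv:2304.05580.

\bibitem{CSH} L.~Chekhov, M.~Shapiro, and Huang Shibo, {\it Characteristic equation for symplectic groupoid and cluster algebras}, arXiv:2101.10323.

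\bibitem{Choi} W.~Choi, {\it Birational Weyl group action on the symplectic groupoid and cluster algebras}, arXiv:2601.18636.

\bibitem{CTT} B.~Collier, N.~Tholozan, and J.~Toulisse, {\it The geometry of maximal representations of surface groups into $SO_0(2,n)$}, Duke Math. J. {\bf 168} (2019) 2873--2949.

\bibitem{Dub} B.~Dubrovin, {\it Geometry of 2D topological field theories}, Lecture Notes in Math. {\bf 1620}, Springer (1996) 120--348.

\bibitem{FW} Y.-W.~Fan and J.~P.~Whang, {\it Surfaces, braids, Stokes matrices, and points on spheres}, arXiv:2009.07104.

\bibitem{FG} V.~Fock and A.~Goncharov, {\it Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES {\bf 103} (2006) 1--211.

\bibitem{GMN} D.~Gaiotto, G.~Moore, and A.~Neitzke, {\it Spectral networks}, Ann. Henri Poincar\'e {\bf 14} (2013) 1643--1731.

\bibitem{GLW} O.~Guichard, F.~Labourie, and A.~Wienhard, {\it Positivity and representations of surface groups}, arXiv:2106.14584.

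\bibitem{GW} O.~Guichard and A.~Wienhard, {\it Positivity and higher Teichm\"uller theory}, arXiv:1802.02833.

\bibitem{Hit} N.~Hitchin, {\it Lie groups and Teichm\"uller space}, Topology {\bf 31} (1992) 449--473.

\bibitem{KLP} M.~Kapovich, B.~Leeb, and J.~Porti, {\it A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings}, Geom. Topol. {\bf 22} (2018) 3827--3923.

\bibitem{Lab} F.~Labourie, {\it Anosov flows, surface groups and curves in projective space}, Invent. Math. {\bf 165} (2006) 51--114.

\bibitem{NR} J.~Nelson and T.~Regge, {\it Homotopy groups and $(2{+}1)$-dimensional quantum gravity}, Nucl. Phys. B {\bf 328} (1989) 190--199.

\bibitem{Th} W.~Thurston, {\it Three-Dimensional Geometry and Topology}, Vol.~1, Princeton Univ. Press, 1997.

\bibitem{Ug} M.~Ugaglia, {\it On a Poisson structure on the space of Stokes matrices}, Int. Math. Res. Not. (1999), no.~9, 473--493.

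\bibitem{Wi} A.~Wienhard, {\it An invitation to higher Teichm\"uller theory}, Proc. ICM 2018, arXiv:1803.06870.

\bibitem{Zh} J.~Zhang, {\it Non-maximal Anosov representations from surface groups to $SO_0(2,3)$}, preprint.

\end{thebibliography}

\end{document}
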